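\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{fullpage}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand\RR{\mathbb R}
\newcommand\FF{\mathbb F}
\newcommand\EE{\mathbb E}
\newcommand\va{\mathbf a}
\newcommand\vb{\mathbf b}
\DeclareMathOperator\srank{srank}
\DeclareMathOperator\rank{rank}
\DeclareMathOperator\Var{Var}

\title{An exponential hardness gap for unbounded-error communication complexity and sign-rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The \emph{unbounded-error communication complexity} of a Boolean function is the least number of bits that two players with private coins must exchange in order to be right with probability greater than $1/2$ on every input. Up to an additive constant, it is the logarithm of the sign-rank of the matrix of the function. We prove that, for every large enough constant $k$, it is NP-hard to distinguish total functions of complexity at most $k$ from those of complexity $\Omega(2^{k/2})$, given their matrices. More precisely, for every constant $t\geq 10$, it is NP-hard to distinguish sign-rank at most $9t^2$ from sign-rank at least $2^t$. Hence, unless $\mathrm P=\mathrm{NP}$, neither parameter can be approximated in polynomial time within a constant factor, or even within a polynomial of its value. The problem of approximating sign-rank was posed by Lee and Shraibman [CCC 2009]. We close with some consequences for sparse matrices and for geometric representations of graphs.
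\end{abstract}

\section{Introduction}

The \emph{sign-rank} of a matrix with entries in $\{-1,+1\}$ is the least rank of a real matrix whose entries are nonzero and have the given signs. Paturi and Simon~\cite{PS} proved that its logarithm coincides, up to an additive constant, with the unbounded-error communication complexity\footnote{This notion and the others used in the introduction are defined in Section~\ref{sec:defs}.} of the matrix. Sign-rank is also the least dimension in which the matrix can be represented by points and homogeneous halfspaces, and for this reason it is called \emph{dimension complexity} in learning theory. Alon, Frankl, and R\"odl~\cite{AFR} showed that most $n\times n$ matrices have sign-rank linear in $n$, and Forster~\cite{Forster} proved a lower bound of $\sqrt n$ for Hadamard matrices.

Linial, Mendelson, Schechtman, and Shraibman~\cite{LMSS} asked for the complexity of computing the sign-rank. Basri et al.~\cite{Basri} and Bhangale and Kopparty~\cite{BK} showed that sign-rank at most $2$ can be recognized in polynomial time, whereas recognizing sign-rank at most $3$ is NP-hard. Their reductions start from the stretchability of pseudoline arrangements and exclude approximation ratios below $4/3$.

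The problem of approximating the sign-rank efficiently was posed by Lee and Shraibman~\cite{LS}. Alon, Moran, and Yehudayoff~\cite{AMY} gave a polynomial-time algorithm with ratio $O(n/\log n)$ for $n\times n$ matrices. Bhangale and Kopparty~\cite{BK} asked whether a constant additive error can be achieved and, for patterns in which zeros are also allowed, whether a constant ratio can be achieved. We know of no published hardness ratio beyond $4/3$. Here we prove that, for each fixed $t\geq 10$, it is NP-hard to distinguish matrices of sign-rank at most $9t^2$ from matrices of sign-rank at least $2^t$. Unless $\mathrm P=\mathrm{NP}$, this answers both questions of~\cite{BK} in the negative. It also excludes every guarantee that is polynomial, or quasi-polynomial, in the sign-rank itself.

Computing the deterministic communication complexity of a function from its matrix was recently proved NP-hard by Hirahara, Ilango, and Loff~\cite{HIL} and by Gaspers, He, and Mackenzie~\cite{GHM}. For the unbounded-error model, hardness of approximation is a more demanding question than it is for sign-rank, because a ratio between two sign-ranks becomes a difference after taking logarithms. Excluding every constant ratio requires a superpolynomial gap in sign-rank, and our gap remains exponential after taking logarithms. We obtain that it is NP-hard to distinguish total functions of unbounded-error communication complexity at most $k$ from those of complexity $\Omega(2^{k/2})$.

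Our reduction starts from label cover and uses long codes, in the manner of Bellare, Goldreich, and Sudan~\cite{BGS} and H\aa stad~\cite{Hastad}. Its basic constraint is in the spirit of those used for hypergraph vertex cover and coloring in~\cite{DGKR,GL}. The analysis uses partitions adapted to semialgebraic relations, a tool familiar from~\cite{APPRS,FPS}. For rank minimization problems in which many entries are unconstrained, such as orthogonality dimension, hardness within every constant factor was proved by Chawin and Haviv~\cite{CH}. The obstacle in our setting is that every entry has a prescribed sign. A low-rank matrix must therefore also single out the entries that carry the constraints, and doing so can cost as much rank as satisfying the constraints by brute force. We overcome this by arranging constraints along a binary tree, so that those at one depth make it cheap to identify the relevant entries at the next depth.

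Section~\ref{sec:defs} contains the definitions. In Section~\ref{sec:enc}, we introduce a way of encoding messages along the edges of a label cover instance and study it by means of semialgebraic tests. In Section~\ref{sec:main}, we compose these encodings and prove the hardness results. Section~\ref{sec:final} collects some consequences and an open question.

\section{Basic definitions}\label{sec:defs}

We write $[n]$ for $\{1,\ldots,n\}$. Logarithms are binary. The \emph{density} of a set $B$ in a nonempty finite set $\Omega$ is $|B\cap\Omega|/|\Omega|$. Random elements of finite sets are uniformly distributed unless otherwise stated. If $p$ is a binary string, $p_{\leq j}$ is its prefix of length $j$.

\subsection*{Matrices and protocols}

A \emph{sign matrix} is a matrix all of whose entries are $-1$ or $+1$. A \emph{realization} of a sign matrix $M$ in $\RR^D$ assigns a vector $\va(r)\in\RR^D$ to each row $r$ and a vector $\vb(c)\in\RR^D$ to each column $c$ so that $M(r,c)\langle\va(r),\vb(c)\rangle>0$ for all $r$ and $c$. The sign-rank $\srank(M)$ is the least $D$ for which there is such a realization.

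In an \emph{unbounded-error protocol} for $M$, one player receives a row $r$ and the other a column $c$. They exchange bits, using private randomness, and must output $M(r,c)$ with probability greater than $1/2$. The \emph{unbounded-error communication complexity} $U(M)$ is the least worst-case number of bits exchanged by such a protocol.

\subsection*{Semialgebraic sets}

A set $S\subseteq\RR^m$ has \emph{complexity at most $\kappa$} if membership in $S$ is determined by the signs (negative, zero, or positive) of at most $\kappa$ real polynomials of degree at most $\kappa$. It is \emph{semialgebraic} if this holds for some $\kappa$. Fixing some of the coordinates does not increase the complexity. By the Tarski--Seidenberg theorem, projections of semialgebraic sets are semialgebraic; see~\cite{BCR}.

\subsection*{Label cover and reductions}

A \emph{label cover instance with $R$ labels} consists of a bipartite multigraph with sides $V_0$ and $V_1$ and nonempty edge set $E$, together with a map $\pi_e:[R]\to[R]$ for each $e\in E$. The endpoint of $e$ in $V_s$ is denoted by $e(s)$. A \emph{labeling} $\lambda:V_0\cup V_1\to[R]$ \emph{satisfies} $e$ if $\pi_e(\lambda(e(0)))=\lambda(e(1))$. The \emph{value} of the instance is the largest fraction of edges satisfied by a labeling.

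Input matrices are given entry by entry. We say that it is \emph{NP-hard to distinguish} one class of inputs from another if some deterministic polynomial-time algorithm maps satisfiable 3-CNF formulas into the first class and unsatisfiable ones into the second.

\section{Encodings and semialgebraic tests}\label{sec:enc}

In Subsection~\ref{ssec:enc}, we define the encodings and state the main result of this section. Subsection~\ref{ssec:sub} contains two auxiliary lemmas and the proof.

\subsection{Encodings at an edge}\label{ssec:enc}

Throughout this section, $\Gamma$ is a finite vector space over $\FF_2$ and $P$ is a nonempty finite set of \emph{positions}. Each $p\in P$ has a \emph{side} $\sigma(p)\in\{0,1\}$. A \emph{message} is an element $\tau=(\tau_p)_{p\in P}$ of $\Gamma^P$.

Consider a label cover instance with $R$ labels. We regard the elements of $\Gamma^R$ as functions from $[R]$ to $\Gamma$. For each edge $e$ and each $A\subseteq[R]$, let
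\[ F_0(e,A)=[R]\setminus\pi_e^{-1}(A)\qquad\text{and}\qquad F_1(e,A)=A. \]
We say that $x=(x_p)_{p\in P}\in(\Gamma^R)^P$ \emph{encodes $\tau$ at $e$} if there are $A\subseteq[R]$ and $y_0,y_1\in\Gamma^R$ such that
\begin{equation}\label{eq:enc}
 x_p(\ell)=\tau_p+y_{\sigma(p)}(\ell)\qquad\text{for all }p\in P\text{ and all }\ell\in F_{\sigma(p)}(e,A).
\end{equation}
A labeling that satisfies $e$ reveals the message on one of the two sides, up to a common translation.

\begin{lem}\label{lem:decode} If $x$ encodes $\tau$ at $e$ and $\lambda$ satisfies $e$, then there are $s\in\{0,1\}$ and $\gamma\in\Gamma$ such that $x_p(\lambda(e(s)))=\tau_p+\gamma$ for every $p\in P$ with $\sigma(p)=s$.\end{lem}
\begin{proof} Let $A$, $y_0$, and $y_1$ be as in~\eqref{eq:enc}. Let $s=1$ if $\lambda(e(1))\in A$, and $s=0$ otherwise. Since $\lambda$ satisfies $e$, in both cases $\lambda(e(s))\in F_s(e,A)$. Take $\gamma=y_s(\lambda(e(s)))$.\end{proof}

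The situation is different when the instance has small value. An \emph{$(m,\kappa)$-test} consists of a map $\alpha_p:V_{\sigma(p)}\times\Gamma^R\to\RR^m$ for each $p\in P$ and a set $S_\tau\subseteq(\RR^m)^P$ of complexity at most $\kappa$ for each message $\tau$. The maps $\alpha_p$ are arbitrary. We write
\[ \alpha(e,x)=\bigl(\alpha_p(e(\sigma(p)),x_p)\bigr)_{p\in P}. \]
An edge $e$ \emph{passes} the test if $\alpha(e,x)\in S_\tau$ for all $x$ and $\tau$ such that $x$ encodes $\tau$ at $e$. The theorem below says that, at a typical edge that passes, a random $x$ is accepted for all messages at once. It is essential that $\delta$ does not depend on $R$.

\begin{thm}\label{thm:test} For all $\Gamma$, $P$, $m$, $\kappa$, and $\eta>0$, there is $\delta>0$ with the following property. Consider a label cover instance of value at most $\delta$, with any number $R$ of labels, and any $(m,\kappa)$-test. If $e\in E$ and $x\in(\Gamma^R)^P$ are random and independent, then
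\[ \Pr\bigl[\,e\text{ passes the test and }\alpha(e,x)\notin S_\tau\text{ for some }\tau\in\Gamma^P\,\bigr]\leq\eta. \]
\end{thm}

\subsection{Partitions and subcubes}\label{ssec:sub}

We use Matou\v sek's simplicial partition theorem in the following form, in which zero counts as a sign.

\begin{thm}[\cite{Mat}]\label{thm:mat} For each $d\geq 2$ there is a constant $C_d$ such that, for all integers $2\leq h<n$, every set of $n$ points in $\RR^d$ has a partition into classes of at least $h$ and fewer than $2h$ points with the following property. Each affine function has constant sign on all but at most $C_d(n/h)^{1-1/d}$ of the classes.\end{thm}

The next lemma is a routine consequence. A set \emph{splits} a class if it contains some, but not all, of the elements of the class.

\begin{lem}\label{lem:part} For all $m$, $\kappa$, and $\varepsilon>0$, there is $N_0$ with the following property. For every finite set $\Omega$ and every map $\alpha:\Omega\to\RR^m$, there is a partition of $\Omega$ into at most $N_0$ classes such that, for every $S\subseteq\RR^m$ of complexity at most $\kappa$, the classes split by $\alpha^{-1}(S)$ have at most $\varepsilon|\Omega|$ elements in total.\end{lem}
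\begin{proof} Map each $z\in\Omega$ to the vector of values at $\alpha(z)$ of all monomials of degree at most $\kappa$, and append one coordinate that makes this map injective. This identifies $\Omega$ with a set of $n=|\Omega|$ points in $\RR^d$, where $d\geq2$ depends only on $m$ and $\kappa$. Polynomials of degree at most $\kappa$ in $\alpha(z)$ become affine functions.

Fix an integer $\rho\geq 2$ with $4\kappa C_d\rho^{-1/d}\leq\varepsilon$ and let $N_0=2\rho$. If $n<2\rho$, take the partition into singletons. Otherwise, apply Theorem~\ref{thm:mat} with $h=\lceil n/\rho\rceil$. There are at most $\rho$ classes, each with at most $4n/\rho$ elements. If a class is split by $\alpha^{-1}(S)$, then one of the polynomials describing $S$ does not have constant sign on it. Hence the split classes have at most $\kappa C_d\rho^{1-1/d}\cdot 4n/\rho\leq\varepsilon n$ elements.\end{proof}

If $X\subseteq[R]$ and $y\in\Gamma^R$, the \emph{subcube} $C(X,y)$ is the set of those $z\in\Gamma^R$ that agree with $y$ on $X$. The following lemma is the only place where small value is exploited directly.

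\begin{lem}\label{lem:cube} Let $N$ be a positive integer and consider a label cover instance of value at most $\delta$. For each vertex $v$, let $\mathcal B_v$ be a family of at most $N$ subsets of $\Gamma^R$, each of density at least $1/N$. Call an edge $e$ \emph{good} if there are $A\subseteq[R]$ and $y_0,y_1\in\Gamma^R$ such that, for each $s\in\{0,1\}$, the subcube $C(F_s(e,A),y_s)$ meets every member of $\mathcal B_{e(s)}$. Then the fraction of edges that are not good is at most $128N^{12}\delta$.\end{lem}
\begin{proof} Each character of $\Gamma^R$ has the form $\chi(z)=\prod_\ell\chi_\ell(z(\ell))$, where the $\chi_\ell$ are characters of $\Gamma$. Its \emph{support} is the set of those $\ell$ for which $\chi_\ell$ is nontrivial. For $B\subseteq\Gamma^R$, let $\widehat B(\chi)=\EE_z[1_B(z)\chi(z)]$. For each vertex $v$ and each label $\ell$, define
\[ w_v(\ell)=\sum_{B\in\mathcal B_v}\ \sum_{\chi}\widehat B(\chi)^2, \]
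where $\chi$ ranges over the nontrivial characters whose support has largest element $\ell$. We extend weights additively to sets of labels. By Parseval's identity, $w_v([R])\leq N$.

We first prove the following assertion.
\begin{itemize}
\item[$(*)$] \emph{If $w_v(X)\leq 1/(4N^2)$, then there is $y\in\Gamma^R$ such that every member of $\mathcal B_v$ has density at least $1/(2N)$ in $C(X,y)$.}
\end{itemize}
The density of $B$ in $C(X,y)$ minus its density in $\Gamma^R$ equals $\sum_\chi\widehat B(\chi)\chi(y)$, where the sum is over the nontrivial characters with support contained in $X$. For random $y$, the sum over $B\in\mathcal B_v$ of the squares of these differences thus has expectation at most $w_v(X)$. For some $y$, all the differences are therefore at most $1/(2N)$ in absolute value. This proves $(*)$.

For each edge $e$, let $W_e(\ell)=w_{e(0)}(\pi_e^{-1}(\ell))$ and $W'_e(\ell)=w_{e(1)}(\ell)$. Label the vertices independently, in such a way that $v$ receives $\ell$ with probability at least $w_v(\ell)/N$. Then $e$ is satisfied with probability at least $N^{-2}\sum_\ell W_e(\ell)W'_e(\ell)$. Consequently, the average of $\sum_\ell W_e(\ell)W'_e(\ell)$ over all edges is at most $N^2\delta$. By Markov's inequality, all but a fraction $128N^{12}\delta$ of the edges satisfy
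\begin{equation}\label{eq:corr}
 \sum_{\ell\in[R]}W_e(\ell)W'_e(\ell)\leq\frac1{128N^{10}}.
\end{equation}
We fix such an edge $e$ and show that it is good.

Let $\theta=1/(32N^8)$ and $J=\{\ell:W'_e(\ell)>\theta\}$. By~\eqref{eq:corr}, $W_e(J)\leq 1/(4N^2)$. By $(*)$, there is a subcube $C$, obtained by fixing the coordinates in $\pi_e^{-1}(J)$, in which each member of $\mathcal B_{e(0)}$ has density at least $1/(2N)$. For $y,z\in C$ and $B\in\mathcal B_{e(0)}$, let
\[ A(y,z)=\pi_e(\{\ell:y(\ell)\neq z(\ell)\})\qquad\text{and}\qquad f_B(y)=\min_{z\in B\cap C}W'_e(A(y,z)). \]
If $y\in C$ is random, its restrictions to the blocks $\pi_e^{-1}(\ell)$ with $\ell\notin J$ are independent. Changing $y$ on the block $\pi_e^{-1}(\ell)$ changes $f_B(y)$ by at most $W'_e(\ell)$. The Efron--Stein inequality (see~\cite[Chapter~3]{BLM}) gives
\[ \Var f_B\leq\sum_{\ell\notin J}W'_e(\ell)^2\leq\theta N. \]
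On the other hand, $f_B$ vanishes on $B\cap C$, so $\Var f_B\geq(\EE f_B)^2/(2N)$. It follows that $\EE f_B\leq N\sqrt{2\theta}=1/(4N^3)$. Hence some $y_0\in C$ satisfies $\sum_{B\in\mathcal B_{e(0)}}f_B(y_0)\leq 1/(4N^2)$.

For each $B\in\mathcal B_{e(0)}$, let $z_B\in B\cap C$ attain the minimum defining $f_B(y_0)$, and let $A$ be the union of the sets $A(y_0,z_B)$. Each $z_B$ agrees with $y_0$ outside $\pi_e^{-1}(A)$, so $C(F_0(e,A),y_0)$ meets every member of $\mathcal B_{e(0)}$. Moreover, $w_{e(1)}(A)=W'_e(A)\leq 1/(4N^2)$. By $(*)$, there is $y_1$ such that $C(A,y_1)$ meets every member of $\mathcal B_{e(1)}$. Thus $e$ is good.\end{proof}

The two lemmas yield the main result of this section.

\begin{proof}[Proof of Theorem~\ref{thm:test}] Let $\varepsilon=\eta/(4|P|\,|\Gamma|^{|P|})$ and let $N_0$ be given by Lemma~\ref{lem:part} for $m$, $\kappa$, and $\varepsilon$. Choose an integer $N\geq\max\{|P|\,|\Gamma|N_0,\,N_0/\varepsilon\}$ and let $\delta=\eta/(256N^{12})$. None of these numbers depends on $R$.

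For each $p\in P$ and $v\in V_{\sigma(p)}$, let $\Pi_{p,v}$ be the partition of $\Gamma^R$ that Lemma~\ref{lem:part} provides for the map $\alpha_p(v,\cdot)$. Call a class \emph{large} if its density is at least $1/N$. In each partition, the classes that are not large have total density at most $\varepsilon$. Let $\mathcal B_v$ consist of the translates, by constant functions $[R]\to\Gamma$, of the large classes of all the partitions $\Pi_{p,v}$. By Lemma~\ref{lem:cube}, at most a fraction $\eta/2$ of the edges are not good. It therefore suffices to fix a good edge $e$ that passes the test and a message $\tau$, and to prove that
\begin{equation}\label{eq:one}
 \Pr_x[\alpha(e,x)\notin S_\tau]\leq 2|P|\varepsilon.
\end{equation}
Indeed, the sum of these bounds over all messages is $\eta/2$.

Let $A$, $y_0$, and $y_1$ witness that $e$ is good. Let $p\in P$, let $s=\sigma(p)$, and let $B$ be a large class of $\Pi_{p,e(s)}$. The translate of $B$ by the constant $\tau_p$ meets $C(F_s(e,A),y_s)$. Hence $B$ contains an element $z$ with $z(\ell)=\tau_p+y_s(\ell)$ for all $\ell\in F_s(e,A)$. We fix one such element as the \emph{representative} of $B$ for $p$.

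Given $x$, let $x'_p$ be the representative of the class of $x_p$ if this class is large, and let $x'_p=x_p$ otherwise. Thus $x'_p$ depends only on $x_p$ and lies in the same class. With probability at least $1-|P|\varepsilon$, all the classes involved are large. In that case $x'$ encodes $\tau$ at $e$, and so $\alpha(e,x')\in S_\tau$.

Now pass from $x$ to $x'$ by replacing one position at a time, in a fixed order. When position $p$ is replaced, the current values at the other positions are independent of $x_p$. Once they are fixed, membership in $S_\tau$ is equivalent to the membership of the $p$-component in a subset of $\RR^m$ of complexity at most $\kappa$. The replacement can affect this only if the class of $x_p$ is split by the preimage of that subset under $\alpha_p(e(\sigma(p)),\cdot)$, which has probability at most $\varepsilon$. Hence the probability that exactly one of $\alpha(e,x)$ and $\alpha(e,x')$ lies in $S_\tau$ is at most $|P|\varepsilon$. This proves~\eqref{eq:one}.\end{proof}

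\section{Hardness of sign-rank and unbounded-error communication}\label{sec:main}

This section is devoted to the reduction. We need two known results. The first follows from the PCP theorem and the parallel repetition theorem.

\begin{thm}[\cite{ALMSS,AS,Raz}]\label{thm:lc} For every $\delta>0$, there is $R$ such that it is NP-hard to distinguish label cover instances with $R$ labels and value $1$ from those with $R$ labels and value at most $\delta$.\end{thm}

\begin{thm}[\cite{PS}]\label{thm:ps} There is a constant $c_0$ such that $|U(M)-\log\srank(M)|\leq c_0$ for every sign matrix $M$.\end{thm}

Our main result is the following. The assumption $t\geq 10$ serves only to ensure that $9t^2<2^t$.

\begin{thm}\label{thm:main} For every fixed integer $t\geq 10$, it is NP-hard to distinguish sign matrices of sign-rank at most $9t^2$ from sign matrices of sign-rank at least $2^t$. This holds even for matrices having exactly $2^t$ positive entries in each column.\end{thm}

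\begin{cor}\label{cor:upp} There is a constant $c_1>0$ such that, for every sufficiently large fixed integer $k$, it is NP-hard to distinguish sign matrices $M$ with $U(M)\leq k$ from those with $U(M)\geq c_12^{k/2}$. Moreover, unless $\mathrm P=\mathrm{NP}$, there is no polynomial-time algorithm that, given $M$, outputs:
\begin{enumerate}[(i)]
\item a number between $U(M)$ and $f(U(M))$, where $f$ is nondecreasing and $f(k)=o(2^{k/2})$; or
\item a number between $\srank(M)$ and $f(\srank(M))$, where $f$ is nondecreasing and $f(r)=2^{o(\sqrt r)}$.
\end{enumerate}\end{cor}

Both proofs appear at the end of the section, after the construction and one lemma for each side of the gap. From now on $t$ is fixed, and a \emph{constant} is a quantity that depends only on $t$.

\subsection{The matrix associated with a formula}

A \emph{node} of \emph{depth} $j$ is a binary string of length $j$, where $0\leq j\leq t$. The nodes of depth $t$ are the \emph{leaves}. Informally, a column of our matrix places a key at each node of positive depth, a row guesses the keys along the path to one leaf, and the entry is positive when the guess is right. The keys at depth $i$ are required to encode the keys at depth $i+1$ in $i$ ways, one for each bit that can be used to divide the nodes of depth $i$ into two sides. For a satisfiable formula, Lemma~\ref{lem:decode} will allow us to check the guess cheaply below all but one of these nodes.

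Let $T=t(t-1)/2$. List the pairs $(i,d)$ with $1\leq d\leq i\leq t-1$ as $(i_1,d_1),\ldots,(i_T,d_T)$, so that $i_1\geq i_2\geq\cdots\geq i_T$. Let $i_0=t$. For $0\leq g\leq T$, let $P_g=\{0,1\}^{i_g}$. For $g\in[T]$, the side of $q\in P_g$ is $\sigma_g(q)=q_{d_g}$.

We now define, by induction on $g$, finite vector spaces $Z_0,\ldots,Z_T$ over $\FF_2$ and several constants. We use the notation
\[ X_g=Z_g^{P_g},\qquad Y_g=X_0\times\cdots\times X_{g-1},\qquad K_j=\prod_{g\,:\,i_g=j}Z_g\quad(j\in[t]). \]
The elements of $K_j$ are the \emph{keys} for depth $j$. Let $Z_0=\FF_2$, so that $K_t=\FF_2$. Suppose that $g\in[T]$ and that $Z_0,\ldots,Z_{g-1}$ have been defined. Then $Y_g$ and $K_{i_g+1}$ are defined too, and we proceed as follows.

\begin{enumerate}[(1)]
\item Let $\Gamma_g=K_{i_g+1}\times K_{i_g+1}$. The two components of $\gamma\in\Gamma_g$ are written $\gamma[0]$ and $\gamma[1]$.

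\item Let $D=2^t-1$. Consider the space of all families $(\va_{p,y})$ of vectors in $\RR^D$, indexed by the leaves $p$ and the elements $y=(x_0,\ldots,x_{g-1})$ of $Y_g$. By grouping the leaves according to their prefixes of length $i_g$, we identify this space with $(\RR^{m_g})^{P_g}$, where $m_g=D\,2^{t-i_g}|Y_g|$. For each $Y\subseteq Y_g$, let $S_g(Y)$ be the set of families that satisfy
\[ \forall\,y=(x_0,\ldots,x_{g-1})\in Y\quad\exists\,\vb\in\RR^D\quad\forall\,p\in\{0,1\}^t:\quad(-1)^{x_{0,p}}\langle\va_{p,y},\vb\rangle>0. \]
These finitely many sets are semialgebraic, by the Tarski--Seidenberg theorem. Let $\kappa_g$ be an upper bound on their complexities.

\item Let $\delta_g$ be given by Theorem~\ref{thm:test} for $\Gamma_g$, $P_g$ (with sides $\sigma_g$), $m_g$, $\kappa_g$, and $\eta=1/(2T)$.

\item Let $R_g$ be given by Theorem~\ref{thm:lc} for $\delta_g$, and let $Z_g=\Gamma_g^{R_g}$.
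\end{enumerate}

An \emph{assignment} is a tuple $x=(x_0,\ldots,x_T)$ with $x_g=(x_{g,q})_{q\in P_g}\in X_g$. It gives each node $q$ of depth $j\in[t]$ the key
\[ k_x(q)=(x_{g,q})_{g\,:\,i_g=j}\in K_j. \]
For each $g\in[T]$, it also determines the message
\[ \tau_g(x)=\bigl((k_x(q0),k_x(q1))\bigr)_{q\in P_g}\in\Gamma_g^{P_g}. \]
Notice that $\tau_g(x)$ depends only on $x_0,\ldots,x_{g-1}$.

Let $\varphi$ be a 3-CNF formula. For each $g\in[T]$, let $L_g$ be the label cover instance with $R_g$ labels produced from $\varphi$ by Theorem~\ref{thm:lc}. It has value $1$ if $\varphi$ is satisfiable, and value at most $\delta_g$ otherwise. Denote its sides by $V_{g,0}$ and $V_{g,1}$ and its edge set by $E_g$.

A \emph{configuration} is a pair $(e,x)$, where $e=(e_1,\ldots,e_T)\in E_1\times\cdots\times E_T$ and $x$ is an assignment. It is \emph{$g$-valid} if $x_g$ encodes $\tau_g(x)$ at $e_g$. This condition involves only $e_g$ and $x_0,\ldots,x_g$. We define the sign matrix $M_\varphi$ as follows.
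\begin{itemize}
\item The columns are the configurations that are $g$-valid for every $g\in[T]$.
\item The rows are all the tuples
\begin{equation}\label{eq:row}
 r=(p_1,k_1,p_2,k_2,\ldots,p_t,k_t,v_1,\ldots,v_T),
\end{equation}
where $p=p_1\ldots p_t$ is a leaf, $k_j\in K_j$ for each $j\in[t]$, and $v_g\in V_{g,p_{d_g}}$ for each $g\in[T]$.
\item The entry in row $r$ and column $(e,x)$ is $+1$ if $k_j=k_x(p_{\leq j})$ for all $j\in[t]$ and $v_g=e_g(p_{d_g})$ for all $g\in[T]$. Otherwise it is $-1$.
\end{itemize}
Each column has exactly one positive entry for each leaf. Since $T$, the numbers $R_g$, and the number of assignments are constants, $M_\varphi$ can be computed from $\varphi$ in polynomial time.

\subsection{Bounds on the sign-rank}

The upper bound combines two standard devices: representing a pattern with few sign changes by a univariate polynomial~\cite{AFR}, and testing equalities by means of squared differences (see, for instance,~\cite{HHPTZ}).

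\begin{lem}\label{lem:yes} If $\varphi$ is satisfiable, then $\srank(M_\varphi)\leq 9t^2$.\end{lem}
\begin{proof} For each $g\in[T]$, fix a labeling $\lambda_g$ that satisfies all the edges of $L_g$. Let $c=(e,x)$ be a column. By Lemma~\ref{lem:decode}, we can choose a side $s=s_g(c)$ and an element $\gamma_g(c)\in\Gamma_g$ such that
\begin{equation}\label{eq:dec}
 x_{g,q}\bigl(\lambda_g(e_g(s))\bigr)[\beta]=k_x(q\beta)+\gamma_g(c)[\beta]
\end{equation}
for all $\beta\in\{0,1\}$ and all $q\in P_g$ with $q_{d_g}=s$.

For a row $r$ as in~\eqref{eq:row}, let $z_g\in Z_g$ be the component of $k_{i_g}$ with index $g$, and let
\[ \xi_g(r)=z_g(\lambda_g(v_g))[p_{i_g+1}]+k_{i_g+1}\in K_{i_g+1}. \]
Equation~\eqref{eq:dec} has the following consequence.
\begin{itemize}
\item[$(**)$] \emph{Suppose that $p_{d_g}=s_g(c)$, $v_g=e_g(p_{d_g})$, and $k_{i_g}=k_x(p_{\leq i_g})$. Then $\xi_g(r)=\gamma_g(c)[p_{i_g+1}]$ if and only if $k_{i_g+1}=k_x(p_{\leq i_g+1})$.}
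\end{itemize}

Let $\nu$ assign distinct integers to all the vertices and keys. Define a real matrix $Q$ by
\[ Q(r,c)=\sum_{g\in[T]}\Bigl(\nu(v_g)-\nu\bigl(e_g(p_{d_g})\bigr)\Bigr)^2+\sum_{g\in[T]}\mathbf 1_{\{p_{d_g}=s_g(c)\}}\Bigl(\nu(\xi_g(r))-\nu\bigl(\gamma_g(c)[p_{i_g+1}]\bigr)\Bigr)^2. \]
Its entries are nonnegative integers. A matrix with entries of the form $\omega(c)(\phi(r)-\psi(c))^2$ has rank at most $3$. Each term of the first sum has this form on each of the two sets of rows obtained by fixing $p_{d_g}$. Each term of the second sum has this form on each of the four sets of rows obtained by fixing $p_{d_g}$ and $p_{i_g+1}$. Hence
\[ \rank Q\leq 6T+12T=9t(t-1). \]

For each $i\in\{0,\ldots,t-1\}$, let $q^i(c)$ be the node of depth $i$ whose $d_g$-th bit is $1-s_g(c)$ for every $g$ with $i_g=i$. In particular, $q^0(c)$ is the empty string. We say that $r$ \emph{deviates from $c$ at depth $j$} if $j$ is the least index with $k_j\neq k_x(p_{\leq j})$. We call $r$ \emph{exceptional for $c$} if, for some $i\in\{0,\ldots,t-1\}$, it deviates from $c$ at depth $i+1$ and $p_{\leq i}=q^i(c)$.

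Order the rows lexicographically as tuples~\eqref{eq:row}, and let $n(r)$ be the place of $r$ in this order. Fix $c$, $i$, and $\beta\in\{0,1\}$, and write $q=q^i(c)$. The rows with $p_{\leq i+1}=q\beta$ that deviate from $c$ at depth $i+1$ are those that begin with
\[ \bigl(q_1,k_x(q_{\leq 1}),\ldots,q_i,k_x(q_{\leq i}),\beta\bigr) \]
and do not continue with $k_x(q\beta)$. They form at most two intervals. Thus the places of the rows that are exceptional for $c$ form at most $4t$ maximal intervals $[l,u]$ of integers. Let $h_c(\zeta)$ be the product of $(\zeta-l+\frac12)(\zeta-u-\frac12)$ over these intervals, and let $H(r,c)=h_c(n(r))$. Then $H(r,c)$ is negative if $r$ is exceptional for $c$, and positive otherwise. Each $h_c$ has degree at most $8t$, so $\rank H\leq 8t+1$.

Let $\Lambda$ be larger than all the absolute values of the entries of $H$. We claim that $H-\Lambda Q$ has the signs of $M_\varphi$. If $M_\varphi(r,c)=+1$, then $r$ is not exceptional for $c$, and $Q(r,c)=0$ by $(**)$. So the entry is positive. If $M_\varphi(r,c)=-1$, one of the following cases occurs.
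\begin{enumerate}[{Case }1:]
\item \emph{$v_g\neq e_g(p_{d_g})$ for some $g$.} Then $Q(r,c)\geq 1$.
\item \emph{$r$ is exceptional for $c$.} Then $H(r,c)<0$.
\item \emph{Neither of the above holds.} Then $r$ deviates from $c$ at some depth $i+1$, and $p_{\leq i}\neq q^i(c)$. Hence $i\geq 1$ and there is $g$ with $i_g=i$ and $p_{d_g}=s_g(c)$. The hypotheses of $(**)$ hold for this $g$, and $k_{i+1}\neq k_x(p_{\leq i+1})$. Thus $Q(r,c)\geq 1$.
\end{enumerate}
In each case the entry of $H-\Lambda Q$ is negative, which proves the claim. Therefore $\srank(M_\varphi)\leq 9t(t-1)+8t+1\leq 9t^2$.\end{proof}

For the lower bound, we use Theorem~\ref{thm:test} to remove the validity conditions one at a time, starting near the root.

\begin{lem}\label{lem:no} If $\varphi$ is unsatisfiable, then $\srank(M_\varphi)\geq 2^t$.\end{lem}
\begin{proof} Suppose that $M_\varphi$ has a realization in $\RR^D$, where $D=2^t-1$, with row vectors $\va(r)$. For each configuration $(e,x)$, whether or not it is a column, and each leaf $p$, let $r(e,x,p)$ be the row~\eqref{eq:row} with leaf $p$ given by
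\[ k_j=k_x(p_{\leq j})\quad(j<t),\qquad k_t=0,\qquad v_g=e_g(p_{d_g})\quad(g\in[T]). \]
This row does not depend on $x_0$. Call $(e,x)$ \emph{separable} if there is $\vb\in\RR^D$ such that
\[ (-1)^{x_{0,p}}\langle\va(r(e,x,p)),\vb\rangle>0\qquad\text{for every leaf }p. \]
If $(e,x)$ is a column, its entry in row $r(e,x,p)$ is $(-1)^{x_{0,p}}$. Hence every column is separable.

Choose $e_1,\ldots,e_T$ and $x_1,\ldots,x_T$ independently at random. For $0\leq g\leq T$, let $\mathcal E_g$ be the following event, which depends only on $e$ and $x_{g+1},\ldots,x_T$:
\begin{quote}
for all $x'_0\in X_0,\ldots,x'_g\in X_g$, if the configuration $(e,(x'_0,\ldots,x'_g,x_{g+1},\ldots,x_T))$ is $g'$-valid for every $g'$ with $1\leq g'\leq g$, then it is separable.
\end{quote}
The event $\mathcal E_T$ always occurs, because columns are separable.

The event $\mathcal E_0$ never occurs. Indeed, given $e$ and $x_1,\ldots,x_T$, the $2^t$ vectors $\va(r(e,x,p))$ lie in $\RR^D$ and so satisfy a nontrivial relation $\sum_p\mu_p\va(r(e,x,p))=0$. Let $x'_{0,p}=0$ if $\mu_p\geq0$, and $x'_{0,p}=1$ otherwise. A vector $\vb$ witnessing the separability of $(e,(x'_0,x_1,\ldots,x_T))$ would satisfy $\sum_p\mu_p\langle\va(r(e,x,p)),\vb\rangle>0$, which is impossible.

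We claim that
\begin{equation}\label{eq:step}
 \Pr[\mathcal E_g\text{ occurs and }\mathcal E_{g-1}\text{ does not}]\leq\frac1{2T}\qquad\text{for each }g\in[T].
\end{equation}
To prove it, we condition on $x_{g+1},\ldots,x_T$ and on all the edges $e_{g'}$ with $g'\neq g$, and we define an $(m_g,\kappa_g)$-test for $L_g$.

Let $p$ be a leaf, let $q=p_{\leq i_g}$, and let $y\in Y_g$. Since $d_g\leq i_g$, the row
\[ r\bigl(e,(y,x_g,x_{g+1},\ldots,x_T),p\bigr) \]
depends on $e_g$ and $x_g$ only through the vertex $v=e_g(\sigma_g(q))$ and the element $z=x_{g,q}$. For arbitrary $v\in V_{g,\sigma_g(q)}$ and $z\in Z_g$, let $r_{p,y}(v,z)$ be the row obtained by putting these values in the corresponding places. For each $q\in P_g$, define
\[ \alpha_q(v,z)=\bigl(\va(r_{p,y}(v,z))\bigr)_{p,y}\in\RR^{m_g}, \]
where $p$ ranges over the leaves with prefix $q$ and $y$ ranges over $Y_g$.

For $g'<g$, the edge $e_{g'}$ is fixed, so $g'$-validity is a property of $y\in Y_g$ alone. The message $\tau_g$ is also a function of $y$ alone. For each $\tau\in\Gamma_g^{P_g}$, let $Y(\tau)$ be the set of those $y\in Y_g$ that are $g'$-valid for all $g'$ with $1\leq g'<g$ and satisfy $\tau_g(y)=\tau$. Let $S_\tau=S_g(Y(\tau))$. This set has complexity at most $\kappa_g$. Neither the maps $\alpha_q$ nor the sets $S_\tau$ depend on $e_g$ or $x_g$, so they form an $(m_g,\kappa_g)$-test.

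By construction, for every $x'_g\in X_g$, we have $\alpha(e_g,x'_g)\in S_\tau$ if and only if the configuration $(e,(y,x'_g,x_{g+1},\ldots,x_T))$ is separable for all $y\in Y(\tau)$. For $y\in Y(\tau)$, this configuration is $g$-valid exactly when $x'_g$ encodes $\tau$ at $e_g$. Consequently:
\begin{enumerate}[(i)]
\item $\mathcal E_g$ occurs if and only if $e_g$ passes the test;
\item $\mathcal E_{g-1}$ occurs if and only if $\alpha(e_g,x_g)\in S_\tau$ for every $\tau$.
\end{enumerate}
Since $L_g$ has value at most $\delta_g$, Theorem~\ref{thm:test} bounds the conditional probability of the event in~\eqref{eq:step} by $1/(2T)$. Averaging proves the claim.

As $\mathcal E_T$ always occurs and $\mathcal E_0$ never does, one of the $T$ events in~\eqref{eq:step} always occurs. Their probabilities add up to at most $1/2$, a contradiction.\end{proof}

The two results stated at the beginning of the section now follow.

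\begin{proof}[Proof of Theorem~\ref{thm:main}] The matrix $M_\varphi$ is computable in polynomial time and has $2^t$ positive entries in each column. Lemmas~\ref{lem:yes} and~\ref{lem:no} give the required bounds.\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:upp}] Let $c_0$ be as in Theorem~\ref{thm:ps} and apply Theorem~\ref{thm:main} with $t=\lfloor 2^{(k-c_0)/2}/3\rfloor$. If $\srank(M)\leq 9t^2$, then $U(M)\leq k$. If $\srank(M)\geq 2^t$, then $U(M)\geq t-c_0$, which is at least $c_12^{k/2}$ for $c_1=2^{-c_0/2}/4$ and all large $k$. This proves the first assertion. An algorithm as in (i) would distinguish these two cases once $f(k)<c_12^{k/2}$. An algorithm as in (ii) would distinguish the two cases of Theorem~\ref{thm:main} once $f(9t^2)<2^t$.\end{proof}

\section{Final remarks}\label{sec:final}

We first observe that Theorem~\ref{thm:main} nearly determines the approximability of sign-rank for sparse matrices. The relevant upper bound is the following.

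\begin{thm}[\cite{AFR}]\label{thm:afr} A sign matrix with at most $\Delta$ positive entries in each column has sign-rank at most $2\Delta+1$.\end{thm}

\begin{cor} For matrices with at most $\Delta$ positive entries in each column, where $\Delta$ is a large constant, sign-rank can be approximated within ratio $2\Delta+1$, and it is NP-hard to approximate within ratio $\Omega(\Delta/\log^2\Delta)$.\end{cor}
\begin{proof} By Theorem~\ref{thm:afr}, the first ratio is achieved by always answering $2\Delta+1$. For the second, apply Theorem~\ref{thm:main} with $t=\lfloor\log\Delta\rfloor$.\end{proof}

The gap also carries over to two graph parameters studied in~\cite{RRS}, through their standard relation to sign-rank. The \emph{dot product dimension} (resp.\ \emph{sphericity}) of a graph is the least $d$ such that its vertices can be mapped to $\RR^d$ so that two different vertices are adjacent exactly when their images have inner product at least $1$ (resp.\ distance at most $1$).

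\begin{cor} For every fixed $t\geq10$, it is NP-hard to distinguish graphs of dot product dimension at most $9t^2+1$ from those of dot product dimension at least $2^t-2$. The same holds for sphericity.\end{cor}
\begin{proof} Given a sign matrix $M$, let $G$ be the graph on its rows and columns in which the columns form a clique, the rows form an independent set, and $r$ is adjacent to $c$ when $M(r,c)=+1$. Let $G'$ arise from $G$ by making the rows a clique as well. Take a realization of $M$ by unit vectors in dimension $\srank(M)$. The points $(\va(r)/2,1/2)$ and $(\vb(c)/2,2)$ show that $G$ has dot product dimension at most $\srank(M)+1$. The points $(\va(r)/2,0)$ and $(\vb(c)/2,1/\sqrt2)$ show that $G'$ has sphericity at most $\srank(M)+1$.

Conversely, suppose that points $u_r,u_c\in\RR^d$ represent $G$ by inner products or $G'$ by distances. For small $\varepsilon>0$, the matrix with entries $\langle u_r,u_c\rangle-1+\varepsilon$ or $1+\varepsilon-\|u_r-u_c\|^2$, respectively, has the signs of $M$ and rank at most $d+2$. The result follows from Theorem~\ref{thm:main}.\end{proof}

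The constants in our reduction grow extremely fast with $t$, and we make no claim about ratios that grow with the size of the matrix. We also leave open whether the bound $9t^2$ in Theorem~\ref{thm:main} can be replaced by an absolute constant. This would exclude an approximation within any function of the optimum.

\end{document}
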